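# Non-negative Least Squares and Convex Quadratic Programming Reduce to Linear Programming in Strongly Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Non-negative least squares (NNLS) with non-negative data can be solved approximately at a cost that involves no matrix constants. We study whether it can be solved *exactly* at a cost that involves no numerical parameter at all. Linear programming (LP) is a special case, and we prove that it is the only obstacle: NNLS has a deterministic strongly polynomial reduction to LP. So does every convex quadratic program and every monotone linear complementarity problem. The algorithm extrapolates, on a logarithmic scale, a box that contains the solution. Its analysis rests on an algebraic fact: the logarithms of all low-complexity rational functions of the input occupy only polynomially many dyadic scales. The reduction is unconditional. Combined with a recently announced strongly polynomial LP algorithm, it makes all of these problems strongly polynomial.

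## 1 Introduction

The non-negative least squares problem

$$\min_{x\ge 0}\ \tfrac12\|Ax-b\|_2^2,\qquad A\in\mathbb R^{m\times n},\ b\in\mathbb R^m, \tag{1.1}$$

is a basic primitive in statistics and optimization. We write NNLS+ for the case $A\ge0$.

Diakonikolas, Li, Padmanabhan and Song [DLPS22] showed that NNLS+ can be solved to multiplicative error $\epsilon$ in $O(\mathrm{nnz}(A)(\log n+1/\sqrt\epsilon))$ operations, whatever the scale of $A$. With restarts they obtain a $\log(1/\epsilon)$ rate, but a data-dependent error-bound constant then enters the cost. Ellipsoid and interior-point methods are exact, but their operation counts grow with the bit length of the data.

The strongest form of scale invariance is a *strongly polynomial* algorithm: an exact one whose operation count is polynomial in $m$ and $n$ alone. Such an algorithm would also solve LP [DHR20], and hence Smale's ninth problem [Sma98]. To our knowledge the converse was open, that is, whether a quadratic objective adds any difficulty beyond LP. We show that it does not.

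### 1.1 Contributions

**(1) Exact NNLS from a linear programming oracle.**

**Theorem 1.1** (Informal; see Theorem 3.5). *For arbitrary $A$ and $b$, problem (1.1) can be solved exactly by solving $\mathrm{poly}(n)$ linear programs of dimension $\mathrm{poly}(m,n)$, with $\mathrm{poly}(m,n)$ further arithmetic operations. On rational inputs, all numbers have polynomial bit length.*

The LP solver is a black box, and no rank or non-degeneracy assumption is made.

**(2) All convex quadratic programs.**

**Theorem 1.2** (Informal; see Theorem 4.3). *Convex quadratic programming and the monotone linear complementarity problem reduce to LP in strongly polynomial time.*

This covers the LASSO, support vector machines and Euclidean projection onto polyhedra. The reduction uses no square roots and no rounding.

**(3) An equivalence.**

**Corollary 1.3.** *If one of the following has a strongly polynomial algorithm, then all do: LP, NNLS+, NNLS, convex quadratic programming, and the monotone linear complementarity problem.*

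Thus non-negative data, which helps for approximate solutions, gives no advantage for exact strongly polynomial solvability.

A recent preprint [SP26] announces a strongly polynomial algorithm for general LP. Granting that result, all five problems are strongly polynomial. We have not verified [SP26], and none of our proofs uses it.

### 1.2 Related Work

Convex quadratic programming is weakly polynomial by [KTK79]. Granot and Skorin-Kapov [GS90] removed the dependence on the linear term and right-hand side for strictly convex programs, but not the dependence on the matrices. Végh [Vég16] gave a strongly polynomial algorithm for separable quadratic flows. Fujishige, Kitahara and Végh [FKV22] bound the cost of NNLS in terms of a circuit imbalance measure of $A$. For general data, the best bounds we know in terms of dimensions alone are subexponential [Gär95].

The closest work is that of De Loera, Haddock and Rademacher [DHR20], who give a strongly polynomial reduction *from* LP *to* the minimum-norm point problem. Ours goes in the opposite direction. Polyhedral approximation [HS90, BN01] also reduces quadratic problems to LP, but the size or number of the LPs grows with the accuracy.

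**Other Related Work.** The standard exact solvers are active-set methods [LH74, Wol76], for which exponential examples are known [DHR20]; see also [DM26]. Width-independent approximation has recently been accelerated for positive LPs [DK26].

We borrow several ideas:

- Solving a complementarity problem by an LP with suitable weights goes back to Mangasarian [Man76].
- Our boxes are modeled on the max central path of [ADLNV22].
- Lemma 3.3 is a nonlinear analogue of the lemma of Goemans used by Radzik [Rad92]. It can also be read as a quantitative form of Abhyankar's inequality for valuations. Its proof is the classical auxiliary-polynomial argument.
- Lemma 4.2 is the inner loop of active-set methods.

**Paper Organization.** Section 2 sets up the problem. Section 3 gives the algorithm and its analysis for quadratics in least-squares form. Section 4 treats general quadratics. Proofs are in the appendices.

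## 2 Notation and Preliminaries

Logarithms are base two. The *scale* of a number $w\ge1$ is $\lfloor\log w\rfloor$. We use the convention $0\cdot\infty=0$.

### 2.1 Useful Definitions and Facts

A *strongly polynomial reduction to LP* is a deterministic algorithm that uses $+,-,\times,/$, comparisons and calls to an LP oracle, and has two properties:

1. On every real input, the number of operations, the number of calls and the dimensions of the LPs are polynomial in the number of input entries.
2. On rational inputs of bit length $L$, every number that occurs has bit length $\mathrm{poly}(L)$.

Such a reduction transfers strong polynomiality both in the real-number model and in the model of [GLS88].

The oracle reports infeasibility or unboundedness, or returns an optimal vertex. All our LPs have non-negative variables, so any LP solver yields a vertex by lexicographic minimization. Gaussian elimination is strongly polynomial [GLS88].

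We also use **Siegel's lemma** [HS00, Lemma D.4.1]. Consider a homogeneous linear system with $p$ unknowns, at most $p/2$ equations, and integer coefficients of absolute value at most $U\ge1$. It has a nonzero integer solution with entries of absolute value at most $pU$.

### 2.2 Problem Setup

Let $n\ge2$, $q\in\mathbb R^n$ and $M\in\mathbb R^{n\times n}$, with $H=(M+M^\top)/2\succeq0$. Write $\|u\|_H^2=u^\top Hu$ and

$$s(x)=Mx+q,\qquad Q=\{x\ge0:\ s(x)\ge0\},\qquad g(x)=\langle x,s(x)\rangle .$$

The *monotone linear complementarity problem* (LCP) asks for $x\in Q$ whose *gap* $g(x)$ is zero. A solution exists if and only if $Q\neq\emptyset$ [CPS92, Theorem 3.1.2], which one oracle call decides. We assume $Q\ne\emptyset$. For the analysis only, we fix a solution $x^\star$ and put $s^\star=s(x^\star)$.

Problem (1.1) is the case $M=A^\top A$, $q=-A^\top b$. More generally, the optimality conditions of

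$$\min\{\tfrac12x^\top Dx+c^\top x:\ Gx\ge d,\ x\ge0\},\qquad D\succeq0,$$

form the monotone LCP with $M=\begin{pmatrix}D&-G^\top\\G&0\end{pmatrix}$ and $q=(c,-d)$. If this LCP has no solution, the program is infeasible or unbounded, and one more LP decides which.

### 2.3 Properties of the Gap

The linearization of $g$ at $v$ is $\ell_v(x)=\langle x,s(v)\rangle+\langle v,s(x)\rangle-g(v)$.

**Proposition 2.1.** *For all $x,v\in\mathbb R^n$:*

*(a) $g(x)=\ell_v(x)+\|x-v\|_H^2$. In particular, $\ell_v(x^\star)\le0$.*

*(b) $g(x)=\langle x,s^\star\rangle+\langle x^\star,s(x)\rangle+\|x-x^\star\|_H^2$.*

*(c) If $x\in Q$, then $\|x-x^\star\|_H^2$, $x_js_j^\star$ and $x_j^\star s_j(x)$ are all at most $g(x)$.*

Let $I$ be the set of indices $j$ such that neither $x_j$ nor $s_j(x)$ vanishes identically on $Q$. Only these indices contribute to $g$ on $Q$. If $I=\emptyset$, every point of $Q$ is a solution, so assume $I\neq\emptyset$. By solving $2n$ LPs and averaging, we find $I$ and a point $\bar x\in Q$ with $\bar x_j>0$ and $s_j(\bar x)>0$ for all $j\in I$.

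A *box of level $\lambda$* is a pair $(X,S)$ of positive vectors indexed by $I$ with $X_jS_j=\lambda$ for all $j$. Its *overflow* is

$$R(X,S)=\max_{j\in I}\ \max\{x_j^\star/X_j,\ s_j^\star/S_j\}.$$

The box is *valid* if $R(X,S)\le1$. By Proposition 2.1(c), the following box is valid:

$$\lambda_0=\max_{j\in I}\frac{g(\bar x)^2}{\bar x_js_j(\bar x)},\qquad X_{0,j}=\frac{g(\bar x)}{s_j(\bar x)},\qquad S_{0,j}=\frac{\lambda_0}{X_{0,j}}. \tag{2.1}$$

## 3 The Algorithm and Its Convergence Analysis

The algorithm alternates between boxes and vertices of $Q$. It uses two subroutines, specified in terms of a number $C=\mathrm{poly}(n)$.

- $\mathrm{Vertex}(X,S)$ takes any box of level $\lambda$. It returns a vertex $v$ of $Q$ with $g(v)\le\frac C4\lambda\,R(X,S)^2$.
- $\mathrm{Range}(v)$ takes a vertex with $g(v)>0$. For each $j\in I$ it returns $\xi_j\in[0,\infty]$ with $x_j^\star\le\xi_j$ and $\xi_js_j^\star\le g(v)/C$.

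> **Algorithm 1.** Start from the box (2.1) and set $v_1=\mathrm{Vertex}(X_0,S_0)$. For $k=1,2,\dots$:
>
> 1. If $g(v_k)=0$, return $v_k$.
> 2. Set $\lambda_k=g(v_k)/C$ and $\xi=\mathrm{Range}(v_k)$.
> 3. Set $X_{k,j}=\mathrm{median}\{\xi_j,\ X_{k-1,j},\ X_{k-1,j}\lambda_k/\lambda_{k-1}\}$ and $S_{k,j}=\lambda_k/X_{k,j}$.
> 4. Extrapolate: $\hat X_j=X_{k,j}^5/X_{k-1,j}^4$ and $\hat S_j=S_{k,j}^5/S_{k-1,j}^4$.
> 5. Let $v_{k+1}$ be whichever of $\mathrm{Vertex}(X_k,S_k)$ and $\mathrm{Vertex}(\hat X,\hat S)$ has the smaller gap.

The first candidate in Step 5 gives linear convergence. The second comes from a momentum step on the logarithms of the side lengths, and it is responsible for strong polynomiality.

### 3.1 Constructing the Subroutines

**Lemma 3.1.** *Suppose $A\in\mathbb R^{m\times n}$ with $H=A^\top A$ is given. With $C=n^2$, Vertex can be implemented by one LP and Range by at most $n+1$ LPs. Each LP has $O(m+n)$ variables and $O(m^3n)$ constraints.*

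Vertex minimizes $\sum_{j\in I}(x_j/X_j+s_j(x)/S_j)$ over $Q$. Range maximizes each coordinate over a polyhedron that contains $x^\star$ and on which the gap is small.

### 3.2 Bounding the Number of Iterations

We measure progress by the *jump* $w_k=\log(\lambda_{k-1}/\lambda_k)$. Let $J=\{j\in I:x_j^\star+s_j^\star>0\}$. For $j\in J$, exactly one of $x_j^\star$ and $s_j^\star$ is positive. Define the *slack*

$$\Delta_{k,j}=\begin{cases}\log(X_{k,j}/x_j^\star)&\text{if }x_j^\star>0,\\ \log(S_{k,j}/s_j^\star)&\text{if }s_j^\star>0.\end{cases}$$

The next lemma says that the jump doubles unless some side of the box is close to the solution and has just moved closer. Both distances are measured relative to the current jump.

**Lemma 3.2.** *Let $k\ge1$ and $g(v_k)>0$. Then $(X_k,S_k)$ is valid, $w_k\ge2$, and $0\le\Delta_{k-1,j}-\Delta_{k,j}\le w_k$ for all $j\in J$. If also $g(v_{k+1})>0$ and $w_{k+1}<2w_k$, then some $j\in J$ satisfies*

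$$\Delta_{k-1,j}\le4w_k\qquad\text{and}\qquad\Delta_{k-1,j}-\Delta_{k,j}\ge w_k/4 .$$

Doubling alone would leave a dependence on $\log L$, because jumps can be arbitrarily large. However, a jump is the logarithm of a ratio of gaps at two *vertices*, and such numbers cannot be spread over many scales. The *norm* of a polynomial is the sum of the absolute values of its coefficients.

**Lemma 3.3** (Few scales). *Fix $\theta\in\mathbb R^N$, an integer $d\ge1$, and $\Lambda\ge4$. Let $F,G$ range over the integer polynomials in $N$ variables that have degree at most $d$, have norm at most $\Lambda$, and do not vanish at $\theta$. The numbers $\log|F(\theta)/G(\theta)|$ that are at least $1$ occupy*

$$O\big(N^2\log(2d)+\log\log\Lambda\big)$$

*scales, uniformly in $\theta$.*

The algorithm never needs to know which scales are occupied. Moving to a vertex skips the empty ones automatically. What remains is a counting argument.

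**Lemma 3.4.** *Let $w_1,\dots,w_T\ge1$ occupy at most $K$ scales, and let $c\ge1$. For each $j$ in a finite set $J$, let $\Delta_{0,j}\ge\Delta_{1,j}\ge\dots\ge\Delta_{T,j}\ge0$. Suppose that for each $k<T$, either $w_{k+1}\ge2w_k$, or some $j$ has $\Delta_{k-1,j}\le cw_k$ and $\Delta_{k-1,j}-\Delta_{k,j}\ge w_k/4$. Then $T\le(8c|J|K+1)K$.*

**Theorem 3.5** (Main Result). *With any correct implementation of Vertex and Range, Algorithm 1 returns an exact solution of the LCP after $O(n^9\log^2n)$ iterations. With the subroutines of Lemma 3.1, it is a strongly polynomial reduction to LP that makes $O(n^{10}\log^2n)$ oracle calls. In particular, this holds for NNLS.*

## 4 General Quadratic Objectives

A general $H\succeq0$ need not be given as $A^\top A$. Gaussian elimination gives only

$$\|u\|_H^2=\sum_{i=1}^m h_i(Au)_i^2,\qquad h_i>0,\quad m\le n, \tag{4.1}$$

and our model has no square roots. A second use of Lemmas 3.3 and 3.4 makes them unnecessary.

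**Lemma 4.1.** *Let $P$ be a nonempty polyhedron in a non-negative orthant, given by linear inequalities. Let $u_1,\dots,u_r$ be affine functions that are non-negative on $P$, and let $\Phi=\max_i h_iu_i^2$ with $h_i>0$. Finding a vertex $z$ of $P$ with $\Phi(z)\le8r^2\min_P\Phi$ reduces to LP in strongly polynomial time.*

We also need to keep intermediate points short.

**Lemma 4.2.** *Given $x\in Q$, one can find in strongly polynomial time a point $x'\in Q$ with $g(x')\le g(x)$. For rational data, the bit length of $x'$ is polynomial in that of $(M,q)$, independently of $x$.*

These two lemmas implement Vertex and Range for every $H\succeq 0$.

**Theorem 4.3.** *The monotone LCP, and hence convex quadratic programming, has a strongly polynomial reduction to LP.*

Corollary 1.3 follows from Theorem 4.3 and the following converse, a variant of the reduction in [DHR20].

**Proposition 4.4.** *LP has a strongly polynomial reduction to NNLS+.*

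## 5 Discussion

For exact solution in strongly polynomial time, least squares with non-negative data, general convex quadratic programming and linear programming are equivalent. We have not optimized the exponents, and the method is not meant to compete with first-order solvers at moderate accuracy. It remains open whether a near-linear number of LP calls suffices. It is also open whether the reduction extends to non-monotone classes such as P-matrix complementarity problems.

## Appendix A: Omitted Proofs from Sections 2 and 3

### A.1 Proof of Proposition 2.1

Expanding $\langle x-v,s(x)-s(v)\rangle=\|x-v\|_H^2$ gives (a). Taking $v=x^\star$ gives (b). For $x\in Q$, all terms on the right of (b) are non-negative, which gives (c). ∎

### A.2 Proof of Lemma 3.1

**Vertex.** Let $v$ be a vertex of $Q$ that minimizes $\sum_{j\in I}(x_j/X_j+s_j(x)/S_j)$. At $x^\star$, each index contributes at most $R=R(X,S)$, by complementarity. So the optimal value is at most $nR$, and

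$$g(v)=\lambda\sum_{j\in I}\frac{v_j}{X_j}\cdot\frac{s_j(v)}{S_j}\le\lambda\Big(\sum_{j\in I}\frac{v_j}{X_j}\Big)\Big(\sum_{j\in I}\frac{s_j(v)}{S_j}\Big)\le\frac{\lambda n^2R^2}{4}.$$

**Range.** Put $y(x)=A(x-v)$ and solve the LP

$$\rho=\min\{\|y(x)\|_\infty:\ x\in Q,\ \ell_v(x)\le0\}.$$

The point $x^\star$ is feasible, so $\rho^2\le\|x^\star-v\|_H^2\le g(v)$. A minimizer $u$ satisfies

$$\|u-x^\star\|_H^2\le g(u)\le\|u-v\|_H^2\le m\rho^2 .$$

Hence $\|y(x^\star)\|_\infty\le(1+\sqrt m)\rho\le2m\rho$.

Let $\mathcal T=\{i\rho/(mn):i\in\mathbb Z,\ |i|\le2m^2n\}$, and define the piecewise linear convex function

$$\psi(y)=\max_{t\in\mathcal T}(2ty-t^2)=y^2-\mathrm{dist}(y,\mathcal T)^2 .$$

Consider the polyhedron

$$P=\Big\{x\in Q:\ \|y(x)\|_\infty\le2m\rho,\ \ \ell_v(x)+\sum_i\psi(y_i(x))\le0\Big\}.$$

It is described by $m$ extra non-negative variables and $O(m^3n)$ inequalities. It contains $x^\star$, because $\psi(y)\le y^2$ and $g(x^\star)=0$. For $x\in P$, Proposition 2.1(a) gives

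$$g(x)\le\sum_i\mathrm{dist}(y_i(x),\mathcal T)^2\le m\Big(\frac{\rho}{2mn}\Big)^2\le\frac{g(v)}{n^2}.$$

Return $\xi_j=\sup_Px_j$. Then $x_j^\star\le\xi_j$, and $\xi_js_j^\star\le g(v)/n^2$ by Proposition 2.1(c). ∎

### A.3 Proof of Lemma 3.2

Assume inductively that $(X_{k-1},S_{k-1})$ is valid. The guarantee of Vertex gives $\lambda_k\le\lambda_{k-1}/4$, so $w_k\ge2$. By the definition of the median,

$$\min\{\xi_j,X_{k-1,j}\}\le X_{k,j}\le\max\{\xi_j,\lambda_k/S_{k-1,j}\}.$$

The left side is at least $x_j^\star$. The right side, multiplied by $s_j^\star$, is at most $\lambda_k$, so $s_j^\star\le S_{k,j}$. Thus $(X_k,S_k)$ is valid and the slacks are non-negative.

The ratio $X_{k,j}/X_{k-1,j}$ lies in $[2^{-w_k},1]$. Its product with $S_{k,j}/S_{k-1,j}$ is $2^{-w_k}$, so the latter ratio lies in the same interval. Therefore

$$\delta_j:=\Delta_{k-1,j}-\Delta_{k,j}\in[0,w_k].$$

We have $J\ne\emptyset$, since otherwise every overflow is zero and $g(v_1)=0$. The box $(\hat X,\hat S)$ has level $\lambda_k2^{-4w_k}$. Its overflow $\hat R$ satisfies

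$$\log\hat R=\max_{j\in J}\,(4\Delta_{k-1,j}-5\Delta_{k,j})=\max_{j\in J}\,(4\delta_j-\Delta_{k,j}).$$

The guarantee of Vertex gives $\lambda_{k+1}\le\lambda_k2^{-4w_k}\hat R^2$, that is, $w_{k+1}\ge4w_k-2\log\hat R$.

If $w_{k+1}<2w_k$, then some $j$ has $4\delta_j-\Delta_{k,j}>w_k$. Since $\Delta_{k,j}\ge0$, this gives $\delta_j>w_k/4$. Since $\delta_j\le w_k$, it also gives $\Delta_{k,j}<3w_k$, and so $\Delta_{k-1,j}<4w_k$. ∎

### A.4 Proof of Lemma 3.3

Put $E=2(9d)^N$ and $p=E^{N+1}$, and let

$$B=\log\big(p^2\Lambda^{(N+1)E}\big).$$

**Step 1: any $N+1$ of the numbers nearly satisfy an integer relation.** Let $w_i=\log|F_i(\theta)/G_i(\theta)|$ for $i=0,\dots,N$. We claim that there is a nonzero $e\in\mathbb Z^{N+1}$ with

$$\|e\|_\infty\le E,\qquad|\langle e,w\rangle|\le B. \tag{A.1}$$

For $\alpha\in\{0,\dots,E-1\}^{N+1}$, let $P_\alpha=\prod_iF_i^{\alpha_i}G_i^{E-\alpha_i}$. These $p$ polynomials have degree at most $D=(N+1)Ed$ and norm at most $\Lambda^{(N+1)E}$. The number of monomials of degree at most $D$ is

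$$\binom{D+N}{N}\le\Big(\frac{3(D+N)}N\Big)^N\le(9Ed)^N=\frac p2 .$$

By Siegel's lemma, there are integers $c_\alpha$, not all zero, such that $\sum_\alpha c_\alpha P_\alpha\equiv0$ and $\sum_\alpha|c_\alpha|\le2^B$.

Evaluate this identity at $\theta$ and divide by $\prod_iG_i(\theta)^E$. This gives

$$\sum_\alpha\pm\,c_\alpha\,2^{\langle\alpha,w\rangle}=0,$$

so at least two coefficients are nonzero. Among the indices with nonzero coefficient, let $\alpha$ have the largest value of $\langle\cdot,w\rangle$ and let $\beta\ne\alpha$ have the next largest. Then

$$2^{\langle\alpha,w\rangle}\le|c_\alpha|2^{\langle\alpha,w\rangle}\le2^B2^{\langle\beta,w\rangle}.$$

Hence $e=\alpha-\beta$ satisfies (A.1).

**Step 2: widely separated numbers satisfy no such relation.** Suppose that $w_0>2B$ and $w_{i+1}\ge4Ew_i$ for all $i<N$. Let $t$ be the largest index with $e_t\ne0$. Then

$$|\langle e,w\rangle|\ge w_t-Ew_t\sum_{k\ge1}(4E)^{-k}\ge\tfrac23w_t>B,$$

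which contradicts (A.1).

So there are no $N+1$ occupied scales that exceed $\log(2B)$ and are pairwise at least $\log(8E)$ apart. Selecting scales greedily from below shows that the number of occupied scales is at most

$$\log(2B)+1+N\lceil\log(8E)\rceil=O\big(N^2\log(2d)+\log\log\Lambda\big).\qquad∎$$

### A.5 Proof of Lemma 3.4

Call $k<T$ *exceptional* if $w_{k+1}<2w_k$. Charge it to the pair $(j,a)$, where $j$ is given by the hypothesis and $a$ is the scale of $w_k$.

Just before the first charge to $(j,a)$, the slack of $j$ is less than $c\,2^{a+1}$. Each charge lowers it by at least $2^{a-2}$. The slack never increases and stays non-negative, so the pair is charged at most $8c$ times.

There are therefore at most $8c|J|K$ exceptional indices. They cut the sequence into at most $8c|J|K+1$ blocks. Within a block the scale strictly increases, so each block has at most $K$ terms. ∎

### A.6 Proof of Theorem 3.5

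Let $\theta=(M,q)\in\mathbb R^N$, where $N=n^2+n$. A vertex $v$ of $Q$ solves a nonsingular system of $n$ equations, each of the form $x_j=0$ or $s_j(x)=0$. By Cramer's rule, $v=\pi(\theta)/\delta(\theta)$, where $\delta$ and the entries of $\pi$ are integer polynomials of degree at most $n$ and norm at most $n!$. Hence

$$g(v)=\frac{\pi^\top M\pi+\delta\,q^\top\pi}{\delta^2}.$$

A ratio of two nonzero vertex gaps therefore has the form $F(\theta)/G(\theta)$ of Lemma 3.3, with $d=4n+1$ and $\Lambda=(n^2+n)(n!)^4$.

For $k\ge2$ we have $w_k=\log(g(v_{k-1})/g(v_k))$. By Lemma 3.3, the jumps, including $w_1$, occupy $K=O(n^4\log n)$ scales. By Lemma 3.2, Lemma 3.4 applies with $c=4$ to every initial run of iterations with positive gap. So the algorithm reaches gap zero within $O(nK^2)=O(n^9\log^2n)$ iterations. With the subroutines of Lemma 3.1, each iteration solves at most $n+3$ LPs.

Now let the input be rational, of bit length $L$. Every vertex of $Q$ has length $\mathrm{poly}(L)$, whichever objective produced it. The same bound follows for $\lambda_k$. It also follows for $\rho$ and each finite $\xi_j$, which are optimal values of LPs built from the input and $v_k$. The box (2.1) has polynomial length as well.

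Each $X_{k,j}$ equals $\xi_j$, $X_{k-1,j}$ or $X_{k-1,j}\lambda_k/\lambda_{k-1}$. Its length therefore grows by an additive $\mathrm{poly}(L)$ per iteration, and the number of iterations is polynomial. The extrapolated box is longer by a constant factor and is discarded after use. ∎

## Appendix B: Omitted Proofs from Section 4

### B.1 Proof of Lemma 4.1

By Cramer's rule, the values of $u_i$ and $\Phi$ at vertices of $P$ are ratios of integer polynomials in the data of the lemma. Their degrees and the logarithms of their norms are polynomial in the dimensions. By Lemma 3.3, the logarithms of ratios of such values occupy polynomially many scales. This has the following consequence.

**Claim.** *Let $b_0,b_1,\dots$ be such values, with $b_k\le b_{k-1}/2$ and $b_k\ge\beta>0$. Let $\Gamma\ge1$. Suppose that $b_{k+1}\le b_k^3/b_{k-1}^2$ whenever $b_k^3/b_{k-1}^2\ge\Gamma\beta$. Then the sequence has length polynomial in the dimensions and $\log\Gamma$.*

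To see this, take $w_k=\log(b_{k-1}/b_k)\ge1$ and the single slack $\Delta_k=\log(b_k/\beta)$, which drops by exactly $w_k$. If $w_{k+1}<2w_k$, then $\Delta_k-2w_k<\log\Gamma$, so $\Delta_{k-1}\le(3+\log\Gamma)w_k$. Lemma 3.4 applies.

**A test.** Let $\Phi^\star=\min_P\Phi$. For $V>0$, the procedure $\mathrm{Test}(V)$ returns a vertex with $\Phi\le4r^2V$, or correctly reports that $\Phi^\star>V$.

Put $\tau_i=\sqrt{V/h_i}$. These numbers are used only in comparisons, which are done by squaring. Maintain numbers $t_i\ge\tau_i$, initially $t_i=1+V/h_i$, and an initially empty list for each $i$. Repeat the following.

1. Find a vertex $z$ minimizing $\sum_iu_i/t_i$. If the value exceeds $r$, no point of $P$ has $u_i\le\tau_i$ for all $i$. Report $\Phi^\star>V$.
2. If $u_i(z)\le2r\tau_i$ for all $i$, return $z$.
3. Otherwise choose $i$ with $b:=u_i(z)>2r\tau_i$, and append $b$ to list $i$. If the list has a previous entry $b'$ and $b^3/b'^2\ge2r\tau_i$, set $t_i=b^3/(2rb'^2)$. If not, set $t_i=b/(2r)$.

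The invariant $t_i\ge\tau_i$ is preserved. The next entry of list $i$ is at most $rt_i$. So each list satisfies the Claim with $\beta=2r\tau_i$ and $\Gamma=1$, and the test ends after polynomially many LPs.

**The search.** First find a vertex minimizing $\sum_iu_i$. If the value is zero, return it. Otherwise $\Phi^\star>0$, and we let $b_0$ be the value of $\Phi$ at that vertex.

Suppose the current vertex has value $b_k$. If $k\ge1$, call $\mathrm{Test}(b_k^3/(8r^2b_{k-1}^2))$. If $k=0$, or if that call returns no vertex, call $\mathrm{Test}(b_k/(8r^2))$.

If a vertex is returned, it becomes the current one, with value $b_{k+1}\le b_k/2$. If none is returned, then $b_k<8r^2\Phi^\star$ and we output the current vertex. The sequence satisfies the Claim with $\beta=\Phi^\star$ and $\Gamma=8r^2$, so it has polynomial length.

Every $V$ and $t_i$ is a fixed rational expression in the input and a constant number of vertex values. Hence bit lengths stay polynomial. ∎

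### B.2 Proof of Lemma 4.2

Let $\mathcal A$ be the affine subspace defined by the constraints of $Q$ that are tight at $x$. By Gaussian elimination on $(M,q)$, find one of the following:

- a minimizer $y$ of $g$ on $\mathcal A$; or
- a direction $d$ parallel to $\mathcal A$ along which $g$ decreases linearly.

Its length is polynomial in that of $(M,q)$. If $y\in Q$, return $y$.

Otherwise move from $x$ toward $y$, or along $d$, as far as $Q$ allows. The move along $d$ is finite because $g\ge0$ on $Q$. By convexity, $g$ does not increase. A constraint that is not constant on $\mathcal A$ becomes tight, so $\dim\mathcal A$ drops. Repeating this, we finish within $n+1$ rounds.

For the intermediate points, use homogeneous coordinates. Let $\tilde x$ be proportional to $(x,1)$, let $\tilde y$ be $(y,1)$ or $(d,0)$, and let $a$ be the newly tight constraint. The next point is proportional to $\langle a,\tilde x\rangle\tilde y-\langle a,\tilde y\rangle\tilde x$. This is a linear map of polynomial length applied to $\tilde x$, so lengths grow only additively. ∎

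### B.3 Proof of Theorem 4.3

Compute (4.1), and put $\kappa=32n^2$ and $C=4n\kappa$. We use Lemma 4.1 only with $r\le2n$, so its approximation factor is at most $\kappa$.

We run Algorithm 1 while storing $X_j^2$, $S_j^2$ and $\xi_j^2$ in place of $X_j$, $S_j$ and $\xi_j$. Steps 3 and 4 can be carried out directly on the squares. By Theorem 3.5, it remains to implement the two subroutines.

**Vertex.** Apply Lemma 4.1 to $Q$ with

$$\Phi(x)=\max_{j\in I}\max\{x_j^2/X_j^2,\ s_j(x)^2/S_j^2\}.$$

Since $\Phi(x^\star)=R(X,S)^2$, the returned vertex satisfies

$$g(v)\le n\lambda\Phi(v)\le\tfrac C4\lambda R(X,S)^2 .$$

**Range.** For $v\in Q$ with $g(v)>0$, let $\mathcal C_v$ be the cone of triples $(x,t,u)\ge0$ satisfying

$$Mx+tq\ge0,\qquad\langle x,s(v)\rangle+\langle v,Mx+tq\rangle\le t\,g(v),\qquad|A(x-tv)|\le u .$$

On this cone, let

$$\Phi_v(x,t,u)=\max\{g(v)t^2,\ h_1u_1^2,\dots,h_mu_m^2\}.$$

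By Proposition 2.1, $z^\star=(x^\star,1,|A(x^\star-v)|)$ lies in $\mathcal C_v$, and $\Phi_v(z^\star)=g(v)$.

*Step 1: lower the gap.* Apply Lemma 4.1 to the slice $t=1$ of $\mathcal C_v$. This gives $x\in Q$ with $\ell_v(x)\le0$ and $\|x-v\|_H^2\le n\kappa\,g(v)$. Since $\ell_v(v)=g(v)$, the step size $\eta=1/(2n\kappa)$ gives

$$g(v+\eta(x-v))\le(1-\eta)g(v)+\eta^2n\kappa\,g(v)=(1-\eta/2)\,g(v).$$

Apply Lemma 4.2 to the new point and repeat. If the gap ever becomes zero, the whole algorithm halts with a solution. Otherwise, after $O(n^3\log n)$ repetitions we have a point $v'\in Q$ with

$$0<g(v')\le g(v)/(2n\kappa C).$$

By Lemma 4.2, every iterate has polynomial length.

*Step 2: bound the coordinates.* Fix $j\in I$ and consider the slice $x_j=1$ of $\mathcal C_{v'}$. If it is empty, then $x_j^\star=0$, and we return $\xi_j=0$. Otherwise Lemma 4.1 gives a point $(x,t,u)$ of the slice, with value $\varphi=\Phi_{v'}(x,t,u)$. Return

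$$\xi_j^2=\kappa\,g(v')/\varphi,$$

with $\xi_j=\infty$ if $\varphi=0$.

If $x_j^\star>0$, the slice contains $z^\star/x_j^\star$, where $z^\star$ is formed with $v'$. So $\varphi\le\kappa g(v')/(x_j^\star)^2$. Thus $x_j^\star\le\xi_j$ in every case.

For the other bound, equate parts (a) and (b) of Proposition 2.1. For all $y\in\mathbb R^n$, this gives

$$\langle y,s^\star\rangle+\langle x^\star,s(y)\rangle=\ell_{v'}(y)+2(y-v')^\top H(x^\star-v')-\|x^\star-v'\|_H^2 .$$

Both sides are affine in $y$, so we may homogenize the identity and evaluate it at $(x,t)$. The left side is then at least $x_js_j^\star=s_j^\star$. The first and third terms on the right are non-positive. By Cauchy–Schwarz,

$$s_j^\star\le2\|x-tv'\|_H\,\|x^\star-v'\|_H\le2\sqrt{n\varphi\,g(v')} .$$

If $\varphi=0$, then $s_j^\star=0$. Otherwise $\xi_js_j^\star\le2\sqrt{n\kappa}\,g(v')\le g(v)/C$, as required.

Both subroutines are strongly polynomial reductions. Their outputs have length polynomial in that of the original input, independently of $k$. So the bit-length argument of Appendix A.6 applies to the stored squares. ∎

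### B.4 Proof of Proposition 4.4

By duality, it suffices to solve systems $Bx=d$, $x\ge0$. Let $W=\{(x,t):Bx=td\}\subseteq\mathbb R^p$. The system is solvable exactly when a non-negative vector of $W$ with maximal support has $t>0$. We construct such a vector.

Start with $Z=\emptyset$. Look for $u\in W$ whose coordinates outside $Z$ are non-negative and sum to one. Eliminating the coordinates in $Z$ leaves a system

$$B'u'=0,\qquad \mathbf 1^\top u'=1,\qquad u'\ge0 .$$

Adding multiples of the last equation to the others makes all coefficients and right-hand sides non-negative. One NNLS+ call then solves the system or shows that it is infeasible. If it is solvable, lift the solution to a vector $u\in W$, add its support to $Z$, and repeat.

This produces vectors $u^{(1)},u^{(2)},\dots$ in at most $p$ rounds. At the end, every non-negative vector of $W$ is supported in $Z$. If $Z=\emptyset$, the original system is infeasible.

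Otherwise, let $a$ and $a'$ be the smallest and largest nonzero absolute values among the entries of these vectors, and put $\delta=a/(2pa')$. For each $i\in Z$, the first nonzero term of the sequence $u_i^{(1)},u_i^{(2)},\dots$ is positive. Hence $\sum_k\delta^ku^{(k)}$ is positive on $Z$ and zero elsewhere.

Each NNLS+ instance is obtained directly from the original data by Gaussian elimination, so all bit lengths are polynomial. ∎
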